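\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\RR}{\mathbb R}

\begin{document}

\title[Steady Ricci solitons with one compact split limit]{Steady gradient Ricci solitons with one compact split limit at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53E20; Secondary: 53C20, 53C25}
\keywords{Steady gradient Ricci soliton, Bryant soliton, dimension reduction, reduced volume, \L ojasiewicz inequality}

\begin{abstract}
Let $(M^n,g;f)$ $(n\ge4)$ be a complete steady gradient Ricci soliton such that, outside a compact set, either $\Ric\ge0$ or $f$ has no local minimum. We prove that if its blow-down along a single sequence of points is $N\times\RR$ with $N$ closed, then $N$ is a shrinking Ricci soliton and every blow-down is $N\times\RR$ up to scaling. Noncollapsing and linear curvature decay are conclusions, and neither a bound nor a sign is assumed for the curvature operator. Combining the proof with a theorem of Chan and Lai, we show that such a soliton is the Bryant soliton as soon as it contains a divergent sequence of $\epsilon(n)$-necks.
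\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g;f)$ $(n\ge4)$ be a complete connected steady gradient Ricci soliton which is not Ricci flat. Its scalar curvature $R$ is positive \cite{Chen}, and we scale the metric so that
\begin{equation}\label{soliton}
\Ric=\nabla^2f,\qquad R+|\nabla f|^2=1.
\end{equation}
A \emph{steady soliton} will always mean such a triple. We fix $o\in M$, normalize $f(o)=0$, and put $\rho=d(o,\cdot)$. The flow $\phi_t$ of $-\nabla f$ gives the Ricci flow $g(t)=\phi_t^*g$, and we write $g_p(t)=R(p)g(R(p)^{-1}t)$ for its rescaling at $p$.

We call a closed manifold $(N^{n-1},h)$ a \emph{compact split limit} of $(M,g)$ if, for some sequence $p_i\to\infty$,
\begin{equation}\label{split}
(M,R(p_i)g;p_i)\longrightarrow(N\times\RR,h+dz^2;p_\infty)
\end{equation}
in the smooth Cheeger--Gromov sense. A point $p$ is the \emph{center of an $\epsilon$-neck} if there is an embedding $S^{n-1}\times(-\epsilon^{-1},\epsilon^{-1})\to M$ which takes a point of $S^{n-1}\times\{0\}$ to $p$ and under which $R(p)g$ is $\epsilon$-close in $C^{[1/\epsilon]}$ to the round cylinder of scalar curvature one.

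Zhao and Zhu \cite[Theorem 1.1]{ZZ1} proved that a $\kappa$-noncollapsed steady soliton with $\Rm\ge0$ is the Bryant soliton if one sequence $(M,g_{p_i}(t);p_i)$ converges to a shrinking quotient cylinder. In this paper we remove the noncollapsing assumption, and we work under either one of the following conditions in place of $\Rm\ge0$:
\begin{itemize}
\item[(A)] $f$ has no local minimum outside some compact set;
\item[(B)] $\Ric\ge-\lambda(\rho)g$ for a nonincreasing integrable function $\lambda:[0,\infty)\to[0,\infty)$.
\end{itemize}
By \eqref{soliton}, (A) holds whenever $\limsup_{x\to\infty}R(x)<1$. Condition (B) holds whenever $\Ric\ge0$ outside a compact set.

\begin{theo}\label{main-bryant}
For each $n\ge4$ there is $\epsilon=\epsilon(n)>0$ with the following property. Let $(M^n,g;f)$ be a steady soliton satisfying {\rm(A)} or {\rm(B)}. If there is a sequence $p_i\to\infty$ of centers of $\epsilon$-necks, then $(M,g)$ is isometric to the Bryant soliton up to scaling.
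\end{theo}

The strongest earlier result in this direction is due to Chan and Lai \cite[Theorem 1.1]{CL}. Using the work of Bamler and Lai \cite{BL} and the positive mass theorem, they removed the curvature assumption from Brendle's theorem \cite{Bre}: \emph{a steady soliton of dimension $n\ge4$ is the Bryant soliton, up to scaling, if $(M,R(q_i)g;q_i)$ converges to the round cylinder $S^{n-1}\times\RR$ for every sequence $q_i\to\infty$.} Their hypothesis implies $R\to0$ \cite[proof of Lemma 2.2]{CL}, and hence (A). Thus Theorem \ref{main-bryant} extends their theorem from all sequences to one, and from convergence to closeness of a fixed size. We use their theorem in the last step of the proof.

Other criteria involving a single limit are stated in terms of the tangent flow at infinity or the asymptotic shrinker \cite{BCDMZ,CMZ2,Heb}, \cite[Lemma 2.2]{CL}. They require a noncollapsed flow with bounded curvature, or a limit of such flows. The recent four-dimensional results \cite{Deng,Fang} assume noncollapsing and nonnegative curvature. Quotient necks cannot be allowed in Theorem \ref{main-bryant}, because of Appleton's solitons \cite{App}.

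Theorem \ref{main-bryant} comes from the proof of the following structure theorem, in which the cross-section is arbitrary. By a \emph{normalized shrinker} we mean a metric $h_*$ with $\Ric(h_*)+\nabla^2\varphi=\frac12h_*$ for some function $\varphi$.

\begin{theo}\label{main-structure}
Let $(M^n,g;f)$ $(n\ge4)$ be a steady soliton satisfying {\rm(A)} or {\rm(B)}. Suppose that it has a compact split limit $(N,h)$. Then a constant multiple $h_*$ of $h$ is a normalized shrinker, and the following hold.
\begin{enumerate}
\item $f/\rho\to1$ at infinity, and the level sets $(\{f=s\},s^{-1}g)$ converge to $(N,h_*)$ in the smooth Cheeger--Gromov sense as $s\to\infty$.
\item For every sequence $q_i\to\infty$, a subsequence of $(M,g_{q_i}(t);q_i)$, $t\le0$, converges to the product of $\RR$ with the self-similar Ricci flow generated by a multiple of $h_*$.
\item $C^{-1}\rho^{-1}\le R$ and $|\Rm|\le C\rho^{-1}$ outside a compact set, and $(M,g)$ is $\kappa$-noncollapsed on all scales for some $\kappa>0$.
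\end{enumerate}
\end{theo}

The closest earlier results are \cite[Theorem 1.2]{ZZ1} and the sequel \cite{ZZ2}. They concern $\kappa$-noncollapsed solitons with $\Rm\ge0$ and $\Ric>0$ outside a compact set. For these, one compact split limit forces all split limits to be compact and of type I, and the curvature decays linearly. Theorem \ref{main-structure} contains these statements and adds the uniqueness of the limit. It also covers cross-sections whose curvature has no sign, such as the products of a sphere with arbitrary positive Einstein manifolds which occur in \cite{DW}. Its proof does not depend on \cite{CL}.

\begin{cor}\label{main-cor}
Let $(M^n,g;f)$ $(n\ge4)$ be a steady soliton with a compact split limit $(N,h)$. Then $(M,g)$ is isometric to the Bryant soliton up to scaling in each of the following cases:
\begin{enumerate}
\item $\Rm\ge0$;
\item $(N,h)$ is a spherical space form, and $M$ has positive Ricci curvature or nonnegative sectional curvature;
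\item $n=4$, $N$ is simply connected, and {\rm(A)} or {\rm(B)} holds.
\end{enumerate}
\end{cor}

Each of the cases (1) and (2) contains \cite[Theorem 1.1]{ZZ1}. Conditions (A) and (B) are used only in Lemma \ref{enclose}, to show that the cross-sections through $p_i$ surround $o$. Condition (A) follows in turn from the conclusion of either theorem. We do not know whether it follows from \eqref{split} alone.

The arguments of \cite{ZZ1,ZZ2} rely on a compactness theorem for $\kappa$-solutions, which controls the geometry near every point. Here we only control a region of length comparable to $r_i=R(p_i)^{-1/2}$, whereas the level sets of $f$ need a length comparable to $r_i^2$ to evolve by the Ricci flow for a definite time. The main new step, Proposition \ref{collar}, bridges this gap without a global curvature bound. We then identify the limit by means of Perelman's reduced distance, and use a \L ojasiewicz inequality to control all the levels in between. Section 2 collects the preliminaries, Section 3 contains the local estimates, and the main results are proved in Section 4.

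\section{Preliminaries}

Put $\Delta_f=\Delta+\nabla_{\nabla f}$. The soliton equation and Kato's inequality give
\begin{equation}\label{identities}
\Delta f=R,\qquad \Delta_ff=1,\qquad \Delta_f|\Rm|\ge-c_n|\Rm|^2\quad\text{where }\Rm\ne0,
\end{equation}
for some $c_n\ge1$. We fix $\eta=\eta(n)>0$ so that $8c_n\eta<1$ and so that $|\Rm|\le\eta$ implies $R\le\frac14$. We use Shi's local estimates \cite{Shi} for $g(t)$ in the following form: if $|\Rm|\le Kr^{-2}$ on $\bigcup_{-r^2\le t\le0}\phi_t(B(x,r))$, then $|\nabla^j\Rm|(x)\le C(n,j,K)r^{-2-j}$.

The Lipschitz distance $d_L(X,Y)$ of two compact metric spaces is the infimum of $\log K$ over all $K$-bi-Lipschitz homeomorphisms $X\to Y$. It vanishes only if $X$ and $Y$ are isometric. An isometry between $C^3$ Riemannian metrics preserves the curvature tensor \cite{CH}.

\subsection{The reduced distance}

Fix $x\in M$. Transported to $(M,g)$ by $\phi_{-\tau}$, Perelman's reduced distance \cite[Section 7]{P} based at $(x,0)$ is
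\[
\ell_x(y,\tau)=\frac1{2\sqrt\tau}\inf_\gamma\int_0^\tau\sqrt t\,\big(R+|\dot\gamma-\nabla f|^2\big)\,dt\ \ge0,
\]
where $\gamma(0)=x$ and $\gamma(\tau)=y$. Write $\ell=\ell_x$ and
\[
u=(4\pi\tau)^{-n/2}e^{-\ell},\qquad V_x(\tau)=\int_Mu(\cdot,\tau)\,dv,\qquad D=\partial_\tau+\nabla_{\nabla f}.
\]
Since the curvature may be unbounded, we explain why Perelman's results remain valid (compare \cite{CZ1}). Put $\sigma=2\sqrt\tau$ and parametrize curves by $\xi=2\sqrt t$. As in \cite{BCMZ,ZZ2}, \eqref{soliton} and an integration by parts give
\begin{equation}\label{mechanical}
\ell=\frac{2S}\sigma-f+\frac{\sigma^2}{12},\qquad S(y,\sigma)=\inf_\gamma\frac12\int_0^\sigma\big(|\gamma'|^2+f(\gamma)\big)\,d\xi.
\end{equation}
The Euler--Lagrange equation is $\nabla_{\gamma'}\gamma'=\frac12\nabla f$. Let $\gamma_v$ be its solution with $\gamma_v'(0)=v\in T_xM$.

Because $|\nabla f|\le1$ and $M$ is complete, $\gamma_v$ exists for all time and minimizers exist. Moreover, the minimizers for $(y,\sigma)$ in a compact subset of $M\times(0,\infty)$ stay in a compact subset of $M$. So the usual local theory applies (see \cite[Chapter 6]{CS} and \cite{KL}). Namely, $S$ is a locally semiconcave viscosity solution of
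\begin{equation}\label{HJ-S}
\partial_\sigma S+\tfrac12|\nabla S|^2=\tfrac12f.
\end{equation}
Let $U_\sigma$ be the set of $v$ for which $\gamma_v$ minimizes on $[0,\sigma']$ for some $\sigma'>\sigma$. Then $v\mapsto\gamma_v(\sigma)$ maps $U_\sigma$ diffeomorphically onto an open set of full measure, where $S$ is smooth and $\nabla S=\gamma_v'$. Along $\gamma_v$ we put
\[
Q_v(\sigma)=\nabla^2S-\sigma^{-1}g.
\]

\begin{lem}\label{reduced}
On any steady soliton the following hold.
\begin{enumerate}
\item We have
\begin{align}
2D\ell+|\nabla\ell|^2-R+\ell/\tau&=0,\label{HJ}\\
2\Delta\ell-|\nabla\ell|^2+R+(\ell-n)/\tau&\le0,\label{elliptic}
\end{align}
the first in the viscosity sense, the second in the sense of distributions for each $\tau$.
\item $V_x$ is nonincreasing and at most $1$. More precisely,
\begin{equation}\label{volume-formula}
V_x(\tau)=\pi^{-n/2}\int_{U_\sigma}\exp\Big(-|v|^2-\int_0^\sigma\xi\big(1-\tfrac\xi\sigma\big)|Q_v(\xi)|^2d\xi\Big)dv.
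\end{equation}
\item The distribution $\omega=\Delta u-Du-Ru$ is a nonnegative measure on $M\times(0,\infty)$ of total mass at most $1$.
\item $\min_M\ell(\cdot,\tau)\le n/2$. Any minimizer $\gamma:[0,\tau]\to M$ for $\ell(y,\tau)$ satisfies
\[
|f(\gamma(t))-f(x)-t|\le2\sqrt{\tau\ell(y,\tau)},\qquad 0\le t\le\tau.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Equation \eqref{HJ} is a restatement of \eqref{HJ-S}. Let primes denote derivatives along $\gamma_v$. Apply $\Delta_f$ to \eqref{HJ-S}. Since $\Ric-\nabla^2f=0$ and $\Delta_ff=1$, Bochner's formula gives $(\Delta S+f')'=\frac12-|\nabla^2S|^2$. For $q=\operatorname{tr}Q_v$ this reads
\[
(\sigma^2q)'=\sigma^2\big(\tfrac12-f''-|Q_v|^2\big).
\]
By \eqref{mechanical}, $(\sigma\ell)'=|\gamma_v'|^2-\sigma f'+\sigma^2/4$. Also $(|\gamma_v'|^2)'=f'$. Thus $(\sigma^2\ell')'=\sigma(\sigma\ell)''=\sigma^2(\frac12-f'')$, and so
\begin{equation}\label{riccati}
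q-\ell'=-\sigma^{-2}\int_0^\sigma\xi^2|Q_v|^2d\xi.
\end{equation}
The Jacobian $J$ of $v\mapsto\gamma_v(\sigma)$ satisfies $(\log J)'=\Delta S$. Hence the left side of \eqref{riccati} is the derivative of $\log(\sigma^{-n}e^{-\ell}J)$, which tends to $-|v|^2$ as $\sigma\to0$. Integration proves (2).

The inequality $q\le\ell'$ says that
\begin{equation}\label{parabolic}
D\ell-\Delta\ell+|\nabla\ell|^2-R+\frac n{2\tau}\ge0
\end{equation}
almost everywhere, for each $\tau$. By semiconcavity, it also holds in the sense of distributions. This gives \eqref{elliptic} and $\omega\ge0$.

Since $Du+Ru=\partial_\tau u+\operatorname{div}(u\nabla f)$, for cutoff functions $\chi(y)$ and $\zeta(\tau)$ we have
\[
\int\chi\zeta\,d\omega=\iint\big(\chi u\,\partial_\tau\zeta+\zeta\langle u\nabla f-\nabla u,\nabla\chi\rangle\big)\,dv\,d\tau.
\]
At $\gamma_v(\sigma)$ we have $|\nabla\ell|\le2+2|v|/\sigma$ and $uJ\le\pi^{-n/2}e^{-|v|^2}$. So $\int_M(u+|\nabla u|)\,dv$ is locally bounded in $\tau$. Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$, we get $\int\zeta\,d\omega=\int V_x\,\partial_\tau\zeta\,d\tau$. This is at most $1$ if $\zeta$ increases from $0$ to $1$ and then decreases to $0$, which proves (3).

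By \eqref{soliton} and the Cauchy--Schwarz inequality,
\[
\Big|\frac d{dt}\big(f(\gamma)-t\big)\Big|=|\langle\nabla f,\dot\gamma-\nabla f\rangle-R|\le\big(R+|\dot\gamma-\nabla f|^2\big)^{1/2}.
\]
The integral of the right side over $[0,\tau]$ is at most $2\sqrt{\tau\ell}$. This gives the second part of (4), and also $d(x,y)\le\tau+2\sqrt{\tau\ell}$. Hence $\ell(\cdot,\tau)$ is proper, locally uniformly in $\tau$. By \eqref{HJ} and \eqref{parabolic}, $(D+\Delta)(\tau\ell-n\tau/2)\le0$ weakly. The maximum principle shows that $\min_M(\tau\ell-n\tau/2)$ is nonincreasing. It tends to $0$ as $\tau\to0$, and (4) follows.
\end{proof}

The next lemma is an $\epsilon$-regularity statement at the unit scale. For flows with bounded curvature, a result of this kind is proved in \cite{CZ2}. In our case it can be read off from \eqref{volume-formula}.

\begin{lem}\label{regularity}
There is $\epsilon_0=\epsilon_0(n)>0$ such that if $|\Rm|(x_0)\ge\eta$, then $V_x(1)\le1-\epsilon_0$ for some $x\in B(x_0,1)$.
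\end{lem}

\begin{proof}
All constants in this proof depend only on $n$. Let $x$ maximize $(1-d(x_0,\cdot))^2|\Rm|$ on $B(x_0,1)$, and define $a>0$ by $|\Rm|(x)=\eta/(4a^2)$. Then $2a\le1-d(x_0,x)$ and $|\Rm|\le a^{-2}$ on $B(x,a)$. As $a\le1$ and $|\nabla f|\le1$, Shi's estimates give $|\nabla\Rm|\le Ca^{-3}$ on $B(x,a/2)$.

Let $v\in U_2$ with $|v|\le1$. In a parallel frame along $\gamma_v$ we have $Q_v=Y'Y^{-1}-\xi^{-1}I$, where $Y$ solves the Jacobi equation
\[
Y''=P_vY,\quad Y(0)=0,\quad Y'(0)=I,\qquad P_v=\tfrac12\Ric-\Rm(\cdot,\gamma_v')\gamma_v'.
\]
For $\xi\le a/4$ we have $|P_v|\le Ca^{-2}$ and $|P_v'|\le Ca^{-3}$. Taylor expansion gives
\[
\big|Q_v(\xi)-\tfrac\xi3P_v(0)\big|\le C\xi^2a^{-3},\qquad 0<\xi\le ca.
\]
The expression $\sup_{|v|\le1}|\frac12\Ric-\Rm(\cdot,v)v|$ is a norm on algebraic curvature tensors, and $v\mapsto P_v(0)$ is $Ca^{-2}$-Lipschitz on the unit ball. So $|P_v(0)|\ge ca^{-2}$ on a subset $W$ of the unit ball of measure at least $c$. For $v\in W\cap U_2$, it follows that $|Q_v(\xi)|\ge c'\xi a^{-2}$ when $\xi\le c'a$. For such $v$ the inner integral in \eqref{volume-formula}, with $\sigma=2$, is at least a positive constant independent of $a$. The vectors in $W\setminus U_2$ do not contribute to \eqref{volume-formula} at all. The lemma follows.
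\end{proof}

\subsection{Closed level hypersurfaces}

By a \emph{level hypersurface} we mean a compact connected component $\Sigma$ of a level set of $f$ on which $\nabla f\ne0$. Let $F_t$ be the local flow of $-\nabla f/|\nabla f|^2$, so that $f\circ F_t=f-t$. If $F_t$ is defined on $\Sigma$ for $0\le t\le L$, the \emph{collar} $\mathcal C(L)=\bigcup_{0\le t\le L}F_t(\Sigma)$ is diffeomorphic to $\Sigma\times[0,L]$. On it,
\begin{equation}\label{collar-metric}
g=|\nabla f|^{-2}dt^2+g_t,\qquad \partial_tg_t=-2|\nabla f|^{-2}\Ric|_{TF_t(\Sigma)}.
\end{equation}

\begin{lem}\label{domain}
A level hypersurface $\Sigma\subset\{f=s\}$ bounds a unique compact domain $\Omega$. The interior of $\Omega$ is a component of $\{f<s\}$.
\end{lem}

\begin{proof}
Since $\Delta f>0$, $M$ is noncompact. By Munteanu and Wang \cite[Corollary 1.1]{MW}, every steady soliton has only one end. If $\Sigma$ did not separate $M$, the associated infinite cyclic cover would be a steady soliton with at least two ends. So $M\setminus\Sigma$ has two components, exactly one of which is bounded. On that component $f<s$, by the strong maximum principle.
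\end{proof}

We say that $\Sigma$ \emph{encloses} $o$ if $o$ lies in the interior of $\Omega$. Note that $\mathcal C(L)\subset\Omega$, and that $F_L(\Sigma)$ bounds the closure of $\Omega\setminus\mathcal C(L)$.

\begin{defi}
Let $\Lambda\ge1$ and $\Lambda r^{-2}<\eta$. A level hypersurface $\Sigma$ is a $(\Lambda,r)$-slice if
\[
\operatorname{diam}\Sigma\le\Lambda r,\qquad \operatorname{vol}\Sigma\ge\Lambda^{-1}r^{n-1},\qquad |\Rm|\le\Lambda r^{-2}\ \text{ on }B(\Sigma,r/\Lambda),
\]
where the diameter and volume are those of the induced metric.
\end{defi}

For a $(\Lambda,r)$-slice, the collar $\mathcal C(r/(2\Lambda))$ is defined and lies in $B(\Sigma,r/\Lambda)$. The following lemma produces slices. Its proof follows \cite[Section 4]{CMZ2}.

\begin{lem}\label{slices}
Let $(M_i,g_i;f_i)$ be steady solitons, $p_i\in M_i$ and $r_i=R(p_i)^{-1/2}$. Suppose that $(M_i,r_i^{-2}g_i;p_i)$ converges smoothly to $(N\times\RR,h+dz^2)$ with $N$ closed. Then $r_i\to\infty$. For large $i$, the point $p_i$ lies on a $(\Lambda,r_i)$-slice $\Sigma_i$, where $\Lambda=\Lambda(N,h)$, and $(\Sigma_i,r_i^{-2}g_i)\to(N,h)$ smoothly.
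\end{lem}

\begin{proof}
We may assume $z(p_\infty)=0$, and it suffices to argue along subsequences. We have $r_i\ge1$. In the metric $r_i^{-2}g_i$, the function $z_i=(f_i-f_i(p_i))/r_i$ satisfies $|\nabla z_i|^2=1-R_{g_i}$ and $\nabla^2z_i=r_i^{-1}\Ric$. So a subsequence converges smoothly to a function $\zeta$ with $\nabla^2\zeta=a\Ric$, where $a=\lim r_i^{-1}$.

On each $N\times\{z\}$ we get $\Delta_h\zeta=aR_h$. As $R_h\ge0$ and $R_h\not\equiv0$, integration gives $a=0$. Hence $\zeta$ is constant on each $N\times\{z\}$ and $|\nabla\zeta|=1$, that is, $\zeta=\pm z$. Therefore the component of $\{z_i=0\}$ through $p_i$ is a graph over $N\times\{0\}$, and it converges smoothly to $N\times\{0\}$.
\end{proof}

In the next proof, the choice of a geodesic which avoids a compact set is borrowed from \cite[Lemma 9.7]{CDM}; see also \cite[Section 3]{CMZ2}.

\begin{lem}\label{enclose}
Suppose that {\rm(A)} or {\rm(B)} holds. Let $\Sigma_i=\partial\Omega_i$ be $(\Lambda,r_i)$-slices which leave every compact set. Then each compact subset of $M$ is contained in $\Omega_i$ for all large $i$.
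\end{lem}

\begin{proof}
For large $i$, a given ball about $o$ is either contained in $\Omega_i$ or disjoint from it. So if the lemma fails, a subsequence of the $\Omega_i$ leaves every compact set. Let $x_i$ minimize $f$ on $\Omega_i$. By Lemma \ref{domain}, the $x_i$ are local minima of $f$, and they tend to infinity. This contradicts (A).

Now assume (B), and let $A>0$. Choose minimizing geodesics from $o$ to the $x_i$. After passing to a subsequence, their points at distance $2A$ from $o$ lie within $A$ of each other. Then $d(x_i,x_j)\le\rho(x_i)+\rho(x_j)-3A$. Fix $i$ and $j$ with $x_j\notin\Omega_i$, and let $c$ be a unit speed minimizing geodesic from $x_i$ to $x_j$. By the last inequality, $m=\min\rho\circ c\ge A$. If this minimum is attained at $t_0$, then $\rho(c(t))\ge\max\{m,|t-t_0|-m\}$. Since $(f\circ c)''\ge-\lambda(\rho\circ c)$ and $\nabla f(x_j)=0$, we obtain
\[
(f\circ c)'\le4m\lambda(m)+2\int_m^\infty\lambda\le8\int_{A/2}^\infty\lambda.
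\]
On the other hand, the critical point $x_i$ is not in the collar of $\Sigma_i$ of depth $L=r_i/(2\Lambda)$. So $c$ meets $F_L(\Sigma_i)$ and later $\Sigma_i$, at two points whose distance is at most $2\Lambda r_i$. Hence $(f\circ c)'\ge1/(4\Lambda^2)$ somewhere. This is impossible for large $A$.
\end{proof}

\section{Geometry below a slice}

Neither (A) nor (B) is assumed in this section.

\subsection{A curvature estimate on long collars}

The third relation in \eqref{identities} allows the curvature to grow like $e^{-f}$ as one moves down from a slice. We exclude this by looking at the reduced volume based where the curvature first reaches $\eta$.

\begin{prop}\label{collar}
Let $\Sigma_i$ be $(\Lambda,r_i)$-slices with $r_i\to\infty$, and let $\delta=(32c_n\Lambda)^{-1}$. For large $i$, the collar $\mathcal C(\delta r_i^2)$ of $\Sigma_i$ is defined, and $|\Rm|\le3\Lambda r_i^{-2}$ on it.
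\end{prop}

\begin{proof}
We suppress the index $i$. Let $L\le2\delta r^2$ be the largest number such that $\mathcal C(L)$ is defined and $|\Rm|\le\eta$ on it. It exists because $M$ is complete and $|\nabla f|^2\ge\frac34$ on such collars. For large $i$ we have $L\ge r/(2\Lambda)$.

\emph{Step 1.} Let $t=f(\Sigma)-f$ and $w=L-t$ on $\mathcal C(L)$. We claim that
\begin{equation}\label{layer}
|\Rm|\le2\Lambda r^{-2}+\eta e^{-w/2}\quad\text{on }\mathcal C(L).
\end{equation}
Put $\alpha=\Lambda r^{-2}(1+t/(2\delta r^2))\le2\Lambda r^{-2}$ and $\beta=\eta e^{-w/2}$. By \eqref{identities},
\[
\Delta_f\alpha=-16c_n\Lambda^2r^{-4}\le-4c_n\alpha^2,\qquad \Delta_f\beta\le-\beta/4.
\]
Let $q$ be the least number with $|\Rm|\le\alpha+q\beta$ on $\mathcal C(L)$, and suppose that $q>1$. We have $|\Rm|\le\alpha$ at $t=0$ and $|\Rm|\le\beta$ at $t=L$. So equality holds at an interior point. There $q\beta\le\eta$, and
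\[
0\ge\Delta_f(|\Rm|-\alpha-q\beta)\ge-2c_n\alpha^2-2c_n(q\beta)^2+4c_n\alpha^2+q\beta/4>0.
\]
This contradiction proves \eqref{layer}.

If $L=2\delta r^2$ for all large $i$, the proposition follows from \eqref{layer}. So assume $L<2\delta r^2$ along a subsequence. Then $|\Rm|(x_0)=\eta$ at some $x_0\in F_L(\Sigma)$. By Lemma \ref{regularity} and Lemma \ref{reduced}(2), there is $x\in B(x_0,1)$ with
\begin{equation}\label{deficit}
V_x(\tau)\le1-\epsilon_0,\qquad\text{where }\tau=r^{1/2}\to\infty.
\end{equation}

\emph{Step 2.} For $0\le t\le\tau$, the point $\phi_{-t}(x_0)$ lies in the collar and satisfies $\frac34t\le w\le t$. By \eqref{layer},
\begin{equation}\label{trajectory}
\int_0^\tau(1+t)R(\phi_{-t}(x_0))\,dt\le C.
\end{equation}
Since $w$ increases at the rate $1-R$ along this curve, the point $y_0=\phi_{1-\tau}(x_0)$ has $w(y_0)=\tau+O(1)$. Thus $B(y_0,\tau/2)$ lies in the collar, and $|\Rm|\le\tau^{-2}$ on it.

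By \eqref{layer} and \eqref{collar-metric}, $g$ is uniformly equivalent to $dt^2+g_0$ on $\mathcal C(L)$. By the Gauss equation and volume comparison, balls of radius $b\le r$ in $(\Sigma,g_0)$ have volume at least $cb^{n-1}$. Hence $\operatorname{vol}B(y_0,\tau/2)\ge c\tau^n$, and the injectivity radius at $y_0$ is at least $c\tau$ \cite{CGT}. It follows that
\begin{equation}\label{euclid}
(M,\tau^{-1}g;y_0)\longrightarrow(\RR^n;0)
\end{equation}
in $C^0_{\rm loc}$, in normal coordinates.

\emph{Step 3.} Fix $A>0$ and $\theta\in(0,1)$. Given $y\in B(y_0,A\sqrt\tau)$, let $c:[0,1]\to M$ be a minimizing geodesic from $y_0$ to $y$. Let $\gamma$ run from $x$ to $x_0$ with speed at most $1$ for $0\le t\le1$, and for $1\le t\le\tau$ put
\[
\gamma(t)=\phi_{\tau-t}\big(c(\chi(t))\big),\qquad \chi(t)=\max\Big\{0,\frac{\sqrt{t/\tau}-\theta}{1-\theta}\Big\}.
\]
On $[1,\theta^2\tau]$ we have $\gamma(t)=\phi_{1-t}(x_0)$. So by \eqref{trajectory}, the interval $[0,\theta^2\tau]$ contributes $O(1)$ to the integral defining $\ell_x(y,\tau)$.

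For $\theta^2\tau\le t\le\tau$, the set $\phi_{\tau-t}(B(y_0,A\sqrt\tau))$ lies in the part of the collar where $w\ge\theta^2\tau/2$. There $|\Rm|\le\tau^{-2}$ for large $i$. Since $\nabla^2f=\Ric$, we get $|d\phi_{\tau-t}|\le1+o(1)$ on $B(y_0,A\sqrt\tau)$, and hence
\[
|\dot\gamma-\nabla f|\le(1+o(1))\,d(y_0,y)\,\dot\chi.
\]
As $\int_0^\tau\sqrt t\,\dot\chi^2dt=(2(1-\theta)\sqrt\tau)^{-1}$, we conclude that
\[
\ell_x(y,\tau)\le\frac{d(y_0,y)^2}{4(1-\theta)\tau}+o(1)
\]
uniformly on $B(y_0,A\sqrt\tau)$. By \eqref{euclid},
\[
\liminf_{i\to\infty}V_x(\tau)\ge(4\pi)^{-n/2}\int_{\{|y|<A\}}e^{-\frac{|y|^2}{4(1-\theta)}}dy.
\]
The right side tends to $1$ as $A\to\infty$ and $\theta\to0$. This contradicts \eqref{deficit}.
\end{proof}

On a long collar, the level sets evolve approximately by the Ricci flow. This is familiar from \cite{Bre,DZ}, and we record the version that we need.

\begin{lem}\label{level-flow}
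Let $\Sigma$ be a level hypersurface whose collar $\mathcal C(\bar tr^2)$ is defined and satisfies $|\Rm|\le Kr^{-2}$. Put $\Sigma^t=F_{tr^2}(\Sigma)$ and $h(t)=r^{-2}F_{tr^2}^*g|_{T\Sigma}$ for $0\le t\le\bar t$.
\begin{enumerate}
\item Let $I\subset(0,\bar t)$ be compact, and let $r$ be large in terms of $n,K,\bar t,I$. Then $|\partial_th|_h\le C$ on $[0,\bar t]$. For $t\in I$ we have $|\nabla^j\Rm_h|\le C_j$ for all $j$, and
\[
\partial_th=-2\Ric_h+O(r^{-1}),\qquad r^2|\Rm_g|\circ F_{tr^2}=|\Rm_h|+O(r^{-1}).
\]
The constants depend only on $n,K,\bar t,I$ and $j$.
\item Let $\Sigma_i$ be $(\Lambda,r_i)$-slices with such collars, where $r_i\to\infty$ and $K,\bar t$ are fixed. Let $t_1\in(0,\bar t)$ and $y_i\in\Sigma_i^{t_1}$. Then a subsequence of the flows
\[
g_i(t)=r_i^{-2}g\big(r_i^2(t-t_1)\big),\qquad 0<t<\bar t,
\]
based at $y_i$, converges smoothly to a Ricci flow $(N'\times\RR,h_\infty(t)+dz^2)$ with $N'$ closed. Moreover, $(\Sigma_i,h_i(t))\to(N',h_\infty(t))$ smoothly for each $t\in(0,\bar t)$.
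\end{enumerate}
\end{lem}

\begin{proof}
(1) The bound for $\partial_th$ follows from \eqref{collar-metric}. We work in the metric $r^{-2}g$. Shi's estimates bound all derivatives of its curvature along $\Sigma^t$, $t\in I$. Since $|\nabla(f/r)|^2=1-O(r^{-2})$ and $\nabla^2(f/r)=r^{-1}\Ric$, the unit normal field $\nu$ of the level sets satisfies $|\nabla^j\nu|\le C_jr^{-1}$ for $j\ge1$. Hence the second fundamental form and the tensor $\Rm(\cdot,\cdot)\nu$ are $O(r^{-1})$, together with all their derivatives. The assertions now follow from the Gauss equation and \eqref{collar-metric}.

(2) Fix $A>0$. In the collar, $f$ decreases along $\phi_t$ at the rate $1-O(r_i^{-2})$. So for $t$ in a compact subset of $(0,\bar t)$ and large $i$, the map $\phi_{r_i^2(t-t_1)}$ sends $B_g(y_i,Ar_i)$ into the collar. On this ball the curvature of $g_i(t)$ is bounded by $K$, and the functions
\[
z_i^t=r_i^{-1}\big(f\circ\phi_{r_i^2(t-t_1)}-f(y_i)+r_i^2(t-t_1)\big)
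\]
satisfy $z_i^t=z_i^{t_1}+O(r_i^{-1})$. As in Step 2 above, the injectivity radius of $g$ at $y_i$ is at least $cr_i$. Hamilton's compactness theorem \cite{Ham95} gives a complete limit flow.

With respect to $g_i(t)$ we have $|\nabla z_i^t|\to1$ and $\nabla^2z_i^t=r_i^{-1}\Ric$. So, along a subsequence, $z_i^t$ converges smoothly to a function $z$ which is independent of $t$ and has unit parallel gradient at each time. This gradient lies in the kernel of $\Ric$, so it does not depend on $t$, and the flow splits. For large $A$, the zero set of $z_i^{t_1}$ in $B_g(y_i,Ar_i)$ is $\Sigma_i^{t_1}$, which has bounded diameter in $g_i(t_1)$. Thus $N'=\{z=0\}$ is closed. For any $t$, the zero set of $z_i^t$ near $N'$ is then a closed hypersurface converging to $N'$. The map $\phi_{r_i^2(t-t_1)}$ takes it into, and hence onto, the connected hypersurface $\Sigma_i^t$.
\end{proof}

\subsection{A classification of limits of slices}

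We now show that limits of slices which enclose $o$ are shrinkers. The argument is a local version of Perelman's construction of the asymptotic soliton \cite[11.2]{P}. The choice of base points on a minimizing $\mathcal L$-geodesic follows \cite{BCMZ,ZZ2}.

\begin{prop}\label{shrinker}
Let $\Sigma_i\subset\{f=s_i\}$ be $(\Lambda,r_i)$-slices which enclose $o$, with $r_i\to\infty$. Suppose that $(\Sigma_i,r_i^{-2}g)$ converges in the Lipschitz distance to a closed manifold $(N,h)$, where $h$ is a $C^3$ metric which is not Ricci flat. Then, along a subsequence, $s_i/r_i^2\to T\in[\delta,\infty)$, and $(N,T^{-1}h)$ is isometric to a smooth normalized shrinker $h_*$ with positive scalar curvature. Moreover, $(T-t)^{-1}h_i(t)\to h_*$ smoothly for each $t\in(0,\delta/2)$. Here $\delta$ and $h_i(t)$ are as in Proposition \ref{collar} and Lemma \ref{level-flow}.
\end{prop}

\begin{proof}
By Proposition \ref{collar}, Lemma \ref{level-flow} applies with $\bar t=\delta$. Since $R(o)>0$, the point $o$ is not in the collar for large $i$. So it is enclosed by $\Sigma_i^\delta$, and $0=f(o)<s_i-\delta r_i^2$. We pass to a subsequence such that $s_i/r_i^2\to T\in[\delta,\infty]$.

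\emph{Step 1: the base points.} Let $\ell=\ell_o$ and $t_1=\delta/2$. By Lemma \ref{reduced}(4), there is a minimizer $\gamma:[0,2s_i]\to M$ from $o$ with
\[
\ell(\gamma(2s_i),2s_i)\le n/2,\qquad |f(\gamma(\tau))-\tau|\le2\sqrt{ns_i}\quad(0\le\tau\le2s_i).
\]
Its endpoint has $f>s_i$. Hence it meets $\Sigma_i^{t_1}$ at a point $y_i=\gamma(\tau_i)$, and
\begin{equation}\label{base}
\tau_i=s_i-t_1r_i^2+O(\sqrt{s_i})\ge s_i/3,\qquad \ell(y_i,\tau_i)\le\sqrt{\frac{2s_i}{\tau_i}}\,\frac n2\le2n.
\end{equation}
Let $(N'\times\RR,h_\infty(t)+dz^2)$ be the limit of $(M,g_i(t);y_i)$ given by Lemma \ref{level-flow}(2). The bound for $\partial_th_i$ shows that
\begin{equation}\label{initial}
d_L\big((N',h_\infty(t)),(N,h)\big)\le Ct.
\end{equation}
The scalar curvature of $h_\infty(t)$ is nonnegative. If it vanished somewhere, the flow would be Ricci flat and static at all earlier times, by the strong maximum principle. Then $h$ would be Ricci flat by \eqref{initial}. Thus it is positive.

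\emph{Step 2: convergence of the reduced distance.} For $0<t\le t_1$, put
\[
\vartheta_i(t)=r_i^{-2}\tau_i+t_1-t,\qquad \ell_i(y,t)=\ell\big(\phi_{r_i^2(t-t_1)}(y),r_i^2\vartheta_i(t)\big).
\]
Then $\ell_i$ is a reduced distance of the flow $g_i(t)$, with backward time $\vartheta_i$. By \eqref{base}, $\vartheta_i(t)\to T-t$ and $\delta/3\le\vartheta_i(t_1)\le\vartheta_i(t)\le3\vartheta_i(t_1)$.

Let $(y,t)$ range over a compact subset of $N'\times\RR\times(0,t_1)$. Extending $\gamma|_{[0,\tau_i]}$ by a $g_i(t_1)$-geodesic from $y_i$ to $y$, we get $0\le\ell_i(y,t)\le C$ from \eqref{base}. Suppose that $\ell_i$ is smooth at $(y,t)$. Let $X$ be the velocity, with respect to $\vartheta_i$, of the minimizing $\mathcal L$-geodesic of $g_i$ ending there. As $R\ge0$, the bound for $\ell_i$ gives $\int_t^{t_1}|X|^2\le C$. So during $[t,t_1]$ this curve stays within bounded distance of $y_i$, where $\Ric$ and $\nabla R$ are bounded, and $|X|\le C$ at some time. The $\mathcal L$-geodesic equation
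\[
\nabla_XX-\tfrac12\nabla R+\tfrac1{2\vartheta_i}X+2\Ric(X)=0
\]
then bounds $|X|$ on all of $[t,t_1]$. Hence $|\nabla\ell_i|(y,t)=|X(t)|\le C$, and $|\partial_t\ell_i|\le C$ by \eqref{HJ}. Thus a subsequence of $\ell_i$ converges locally uniformly to a locally Lipschitz function $\ell_\infty\ge0$ on $N'\times\RR\times(0,t_1)$.

\emph{Step 3: $T$ is finite.} By \eqref{elliptic}, $v_i=e^{-\ell_i/2}$ satisfies $4\Delta v_i\ge(R-n/\vartheta_i)v_i$ weakly, with respect to $g_i(t)$. Suppose that $T=\infty$, and fix $t\in(0,t_1)$. Then $v=e^{-\ell_\infty/2}$ satisfies $4\Delta v\ge Rv\ge cv$ on $N'\times\RR$ for some $c>0$. The function $\bar v(z)=\int_{N'}v(\cdot,z)$ is positive and bounded, and $4\bar v''\ge c\bar v$. This is impossible, since a bounded convex function on $\RR$ is constant.

\emph{Step 4: the soliton equation.} Let $u_i=(4\pi\vartheta_i)^{-n/2}e^{-\ell_i}$. By scaling and Lemma \ref{reduced}(3), $(\partial_t+\Delta-R)u_i$ is a nonnegative measure on $M\times(0,t_1)$ whose mass is at most $\omega(M\times[\tau_i,\infty))$. This tends to zero. So, with $\vartheta=T-t$, the function $u_\infty=(4\pi\vartheta)^{-n/2}e^{-\ell_\infty}$ is a weak solution of the conjugate heat equation. Hence $\ell_\infty$ is smooth. Viscosity solutions are stable under locally uniform convergence, so \eqref{HJ} also passes to the limit. The two equations read
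\begin{align*}
-\partial_t\ell_\infty-\Delta\ell_\infty+|\nabla\ell_\infty|^2-R+n/(2\vartheta)&=0,\\
-2\partial_t\ell_\infty+|\nabla\ell_\infty|^2-R+\ell_\infty/\vartheta&=0.
\end{align*}
They imply that $Z=\big(\vartheta(2\Delta\ell_\infty-|\nabla\ell_\infty|^2+R)+\ell_\infty-n\big)u_\infty$ vanishes. By Perelman's pointwise identity \cite[Proposition 9.1]{P},
\[
0=(\partial_t+\Delta-R)Z=2\vartheta\Big|\Ric+\nabla^2\ell_\infty-\frac{h_\infty+dz^2}{2\vartheta}\Big|^2u_\infty.
\]
Restricting to $N'\times\{0\}$, we see that $(T-t)^{-1}h_\infty(t)$ is a normalized shrinker for each $t\in(0,t_1)$. Its time derivative is a Lie derivative, so its isometry class $h_*$ is independent of $t$. Letting $t\to0$ in \eqref{initial} completes the proof.
\end{proof}

\section{Proofs of main results}

We first recall a result of Sun and Wang \cite[Lemmas 2.2 and 3.1]{SW}. Let $\mu(k)=\mu(k,1)$ denote Perelman's entropy of a metric $k$ on a closed manifold $N^{n-1}$, and let $h_*$ be a normalized shrinker on $N$. Then $h_*$ has a $C^{j,\gamma}$-neighborhood $\mathcal U$, for some $j\gg1$, in which the minimizer $\varphi_k$ for $\mu(k)$ is unique and depends analytically on $k$. Put
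\[
G(k)=\Ric_k+\nabla^2\varphi_k-\tfrac12k.
\]
The gradient of $\mu$ in $L^2\big((4\pi)^{-(n-1)/2}e^{-\varphi_k}dv_k\big)$ is $-G(k)$, and it vanishes exactly at the normalized shrinkers. Moreover, there are $\alpha\in[\frac12,1)$ and $C$ such that
\begin{equation}\label{Loj}
|\mu(k)-\mu(h_*)|^\alpha\le C\|G(k)\|_{L^2},\qquad k\in\mathcal U.
\end{equation}
When $h_*$ has positive scalar curvature, we shrink $\mathcal U$ so that all $k\in\mathcal U$ have positive scalar curvature and the $\varphi_k$ are uniformly bounded in $C^2$.

Simon's method \cite{Sim} was applied with \eqref{Loj} to Ricci flows on closed manifolds in \cite{SW,CMZ1}. We apply it to the level sets of $f$, which solve the Ricci flow up to an integrable error.

\subsection{Proof of Theorem \ref{main-structure}}

\begin{prop}\label{unique}
Under the assumptions of Proposition \ref{shrinker}, the statements {\rm(1)--(3)} of Theorem \ref{main-structure} hold for the shrinker $(N,h_*)$.
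\end{prop}

\begin{proof}
We pass to the subsequence given by Proposition \ref{shrinker}. Whenever they are defined, write
\[
\Sigma_i(s)=F_{s_i-s}(\Sigma_i)\subset\{f=s\},\qquad k_i(s)=s^{-1}F_{s_i-s}^*g|_{T\Sigma_i}.
\]
Let $K_*=\max|\Rm_{h_*}|$ and $b_i=s_i-\delta r_i^2/4$. By Proposition \ref{shrinker} and Lemma \ref{level-flow}(1),
\begin{equation}\label{start}
k_i(b_i)\to h_*\ \text{ smoothly},\qquad b_i\max_{\Sigma_i(b_i)}|\Rm|\to K_*.
\end{equation}
Also $s_i\ge(1+c)b_i$ for some $c>0$, and $s|\Rm|\le C$ on $\Sigma_i(s)$ for $b_i\le s\le s_i$.

Fix a small $\varepsilon\in(0,1)$. Call a level $s$ \emph{good} for $i$ if $\Sigma_i(s)$ is defined and
\begin{equation}\label{good}
d_L(k_i(s),h_*)\le\varepsilon,\qquad s|\Rm|\le2K_*\ \text{ on }\Sigma_i(s).
\end{equation}
Choose $a_0\ge1$ so large that $|\Rm|\le2K_*/a_0$ implies $|\Rm|<\eta$ and $R<R(o)$. For large $i$ the level $b_i$ is good. Let $a_i\ge a_0$ be the least number such that all levels in $[a_i,b_i]$ are good. The hypersurfaces $\Sigma_i(s)$, $a_i\le s\le s_i$, do not pass through $o$, so all of them enclose $o$.

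We claim that the sequence $a_i$ is bounded. Suppose instead that $a_i\to\infty$ along a subsequence.

\emph{Step 1: smooth bounds.} By \eqref{good} and \eqref{collar-metric}, $\Sigma_i(a_i+\sqrt{a_i})$ is a $(\Lambda',\sqrt{a_i})$-slice, with $\Lambda'$ independent of $i$ and $\varepsilon$. Proposition \ref{collar} therefore shows that $\Sigma_i(s)$ is defined, with $s|\Rm|\le C$ on it, for
\[
(1-c)a_i\le s\le(1+c)b_i.
\]
Here $c,C>0$ are independent of $i$ and $\varepsilon$. Apply Lemma \ref{level-flow}(1) with $r=\sqrt s$. For $s\in[a_i,b_i]$ we get $|\nabla^j\Rm_{k_i(s)}|\le C_j$ for all $j$. In the variable $\theta=-\log s\le0$, we also get
\begin{equation}\label{perturbed}
\partial_\theta k_i=-2\Ric_{k_i}+k_i+E_i,\qquad |E_i|\le Ce^{\theta/2}.
\end{equation}

Let $\mathcal K$ be the class of closed manifolds with $d_L(\cdot,h_*)\le\varepsilon$ and $|\nabla^j\Rm|\le C_j$ for all $j$. It is compact in the smooth Cheeger--Gromov topology. Since the $C_j$ do not depend on $\varepsilon$, we may assume that $\varepsilon$ was chosen so small that each member of $\mathcal K$ is isometric to a metric in $\mathcal U$. Elliptic estimates for the Euler--Lagrange equation of $\varphi_k$ bound all derivatives of $G(k)$, uniformly on $\mathcal K$. Fix $\beta\in(0,1)$ with $\alpha(2-\beta)<1$. By interpolation,
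\begin{equation}\label{interpolation}
\|G(k)\|_{C^0}\le C\|G(k)\|_{L^2}^\beta,\qquad k\in\mathcal K.
\end{equation}

\emph{Step 2: the entropy at the two ends.} A subsequence of $k_i(a_i)$ converges smoothly to some $k_\infty\in\mathcal K$, which has positive scalar curvature. By Step 1, the $\Sigma_i(a_i)$ are $(\Lambda'',\sqrt{a_i})$-slices for some $\Lambda''$. Proposition \ref{shrinker} applies to them, with $T=1$. So $k_\infty$ is a normalized shrinker, and \eqref{Loj} gives $\mu(k_\infty)=\mu(h_*)$. Together with \eqref{start}, this yields
\begin{equation}\label{ends}
\mu(k_i(a_i))\to\mu(h_*),\qquad \mu(k_i(b_i))\to\mu(h_*).
\end{equation}

\emph{Step 3: the length of the path.} Write $G=G(k_i)$, and let $\theta$ range over $[-\log b_i,-\log a_i]$. By \eqref{perturbed} and the diffeomorphism invariance of $\mu$,
\[
\frac d{d\theta}\mu(k_i)=2\|G\|_{L^2}^2-\langle G,E_i\rangle_{L^2}\ge\|G\|_{L^2}^2-C_0e^\theta.
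\]
Hence $m(\theta)=\mu(k_i)-\mu(h_*)+(C_0+1)e^\theta$ satisfies $m'\ge\|G\|_{L^2}^2+e^\theta$. In particular, $m$ has at most one zero. Since $\alpha\ge\frac12$, \eqref{Loj} gives $|m|^\alpha\le C\sqrt{m'}$. Thus, by \eqref{interpolation},
\[
\|G\|_{C^0}\le C(m')^{\beta/2}\le Cm'|m|^{-\alpha(2-\beta)}.
\]
By \eqref{ends}, the values of $m$ at both endpoints tend to zero as $i\to\infty$. As $\alpha(2-\beta)<1$, it follows that $\int\|G\|_{C^0}d\theta\to0$. Also $\int\|E_i\|_{C^0}d\theta\le Ca_i^{-1/2}\to0$. After we pull back by the diffeomorphisms generated by $-\nabla\varphi_{k_i}$, the right side of \eqref{perturbed} becomes $-2G+E_i$. Therefore
\[
d_L\big(k_i(a_i),k_i(b_i)\big)\to0,
\]
and $k_\infty$ is isometric to $h_*$. By Lemma \ref{level-flow}(1), $a_i\max_{\Sigma_i(a_i)}|\Rm|\to K_*$. So for large $i$ both inequalities in \eqref{good} are strict at $s=a_i>a_0$. This contradicts the definition of $a_i$, and proves the claim.

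\emph{Step 4: conclusion.} Let $a_*$ be an upper bound for the $a_i$. For $s\ge a_*$ and large $i$, Lemma \ref{domain} shows that $\Sigma_i(s)$ is the boundary of the component of $\{f<s\}$ which contains $o$. So it is independent of $i$, and we denote it by $\Sigma(s)=\partial\Omega(s)$. Since $|\nabla f|\le1$, we have $B(o,s)\subset\Omega(s)$. Hence the $\Sigma(s)$, $s>a_*$, foliate $M\setminus\Omega(a_*)$, and $\Sigma(s)=\{f=s\}$.

On this region $|\Rm|\le2K_*/f$. Thus $|\nabla f|\to1$ at infinity. Following the flow lines of $\nabla f$, we get $f\le\rho\le(1+o(1))f$. As $\varepsilon$ can be arbitrarily small, $(\{f=s\},s^{-1}g)\to(N,h_*)$ in the Lipschitz distance. The convergence is smooth by Lemma \ref{level-flow}(1). This proves (1).

Let $q_i\to\infty$ and $A>0$. Apply Lemma \ref{level-flow}(2) to $\Sigma((1+A)f(q_i))$, at the scale $f(q_i)^{1/2}$, with $t_1=A$ and $\bar t=A+\frac12$. Letting $A\to\infty$, we see that a subsequence of $(M,f(q_i)^{-1}g(f(q_i)t);q_i)$, $t\le0$, converges to a product flow whose compact factor at time $t$ is isometric to $(1-t)h_*$. This factor is self-similar, by the uniqueness of the Ricci flow on closed manifolds. Moreover, $f(q_i)R(q_i)$ converges to a value of $R_{h_*}$, which is positive. This proves (2) and the curvature bounds in (3).

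Finally, if $|\Rm|\le b^{-2}$ on a ball $B(x,b)$, the lower bound for $R$ gives $b\le C\sqrt{1+\rho(x)}$. By (2), such balls have volume at least $\kappa b^n$ for a uniform $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-structure}]
Let $p_i$ be as in \eqref{split}, and let $\Sigma_i$ be the $(\Lambda,r_i)$-slices given by Lemma \ref{slices}. They leave every compact set, because $R>0$ on $M$ and $R\le Cr_i^{-2}\to0$ on $\Sigma_i$. By Lemma \ref{enclose}, they enclose $o$ for large $i$. The metric $h$ is not Ricci flat, since its scalar curvature equals $1$ at some point. Propositions \ref{shrinker} and \ref{unique} now give the theorem.
\end{proof}

\subsection{Proofs of Theorem \ref{main-bryant} and Corollary \ref{main-cor}}

\begin{proof}[Proof of Theorem \ref{main-bryant}]
Fix a $C^4$-ball $\mathcal B$ about the round metric of scalar curvature one on $S^{n-1}$, so small that its members have uniformly positive curvature operator. Lemma \ref{slices} allows the soliton to vary. So an argument by contradiction gives $\epsilon(n)$ and $\Lambda(n)$ with the following property. In any steady soliton, the center $p$ of an $\epsilon$-neck lies on a $(\Lambda,r)$-slice $\Sigma$, where $r=R(p)^{-1/2}\ge1$, and $(\Sigma,r^{-2}g)$ is isometric to a member of $\mathcal B$. We may also assume that
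\begin{equation}\label{neck-mass}
\int_{B(p,r)}R\,dv\ge cr^{n-2}\ge c>0.
\end{equation}

Let $\Sigma_i=\partial\Omega_i$ and $r_i$ correspond to $p_i$. If infinitely many $\Sigma_i$ met a fixed compact set, then the bound $R\le Cr_i^{-2}$ on $\Sigma_i$ would bound these $r_i$, and hence these $p_i$. So the $\Sigma_i$ leave every compact set. By Lemma \ref{enclose}, each compact set lies in $\Omega_i$ for large $i$.

We next show that $r_i\to\infty$. If a subsequence of $r_i$ is bounded, then infinitely many of the balls $B(p_i,r_i)$ are disjoint, and $\int_MR\,dv=\infty$ by \eqref{neck-mass}. But
\[
\int_{\Omega_i}R\,dv=\int_{\Sigma_i}|\nabla f|\le Cr_i^{n-1}
\]
is bounded along that subsequence, which is a contradiction.

A subsequence of $(\Sigma_i,r_i^{-2}g)$ converges in $C^3$ to a metric on $S^{n-1}$ with positive curvature operator. So Propositions \ref{shrinker} and \ref{unique} apply. The shrinker $h_*$ is simply connected and has positive curvature operator. It is therefore a round sphere, by the convergence theorem of Hamilton and B\"ohm--Wilking \cite{BW}. Hence $(M,R(q_i)g;q_i)$ converges to the round cylinder for every sequence $q_i\to\infty$. By the theorem of Chan and Lai stated in the introduction, $(M,g)$ is the Bryant soliton up to scaling.
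\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
In cases (1) and (2), condition (B) holds. So Theorem \ref{main-structure} applies in all three cases.

(1) By Theorem \ref{main-structure}(3), $(M,g)$ is $\kappa$-noncollapsed and has linear curvature decay. Deng and Zhu \cite{DZ} proved that a steady soliton with these two properties and $\Rm\ge0$ is rotationally symmetric. So it is the Bryant soliton.

(2) Suppose first that $\Ric>0$. Then $f$ is proper, bounded below and has positive Hessian, so its regular level sets are spheres. By Theorem \ref{main-structure}(1), $N$ is simply connected. Thus it is a round sphere, and Theorem \ref{main-bryant} applies.

Now suppose that the sectional curvature is nonnegative. It suffices to show that $\Ric>0$. In this case $\Delta_fR_{ij}=-2R_{ikjl}R_{kl}$ is nonpositive. By Hamilton's strong maximum principle \cite[Section 8]{Ham86}, the kernel of $\Ric$ is a parallel distribution of some rank $d$. So the universal cover of $M$ splits off a factor $\RR^d$. Along this factor $f$ is affine and bounded below, and hence constant. If $d>0$, the components of the preimage of $\{f=s\}$ are therefore noncompact. For large $s$ they cover $N$, whose fundamental group is finite. So $d=0$.

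(3) A closed three-dimensional shrinker has constant positive curvature \cite{Ivey}. So $N$ is a round sphere, and Theorem \ref{main-bryant} applies.
\end{proof}

\end{document}
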